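\documentclass[reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\htop}{h_{\mathrm{top}}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\interior}{int}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Thm]{Definition}
\newtheorem{Remark}[Thm]{Remark}

\title[From zero entropy to integrable approximations]{From zero entropy to integrable approximations\\ of sphere maps and Birkhoff return maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

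\begin{abstract}
We use the Nielsen--Thurston classification to approximate conservative surface maps by integrable ones. Our main result is that a smooth area-preserving diffeomorphism of the 2-sphere has zero topological entropy if and only if it is a $C^0$ limit of diffeomorphisms each of which preserves some area form and a Morse--Bott function. This answers a question of Katok on the sphere, in the $C^0$ sense in which Bramham answered it for irrational pseudo-rotations. The approximation extends to the interior of compact surfaces of genus zero. It characterizes the positively curved Riemannian 2-spheres whose geodesic flow has zero entropy in terms of their Birkhoff return maps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Nielsen--Thurston classification \cite{Thu88} attaches a model map to every finite invariant set of a surface homeomorphism. In dynamics it usually serves as a lower bound: the orbits of a pseudo-Anosov model are shadowed by orbits of the homeomorphism \cite{Han85}, and so they cannot be perturbed away \cite{Boy94}. In this article we use the classification in the other direction. When the finite set is almost dense and the model has no pseudo-Anosov part, we realize its isotopy class by an integrable map that is uniformly close to the given one.

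Our starting point is the work of Alves and Mazzucchelli \cite{AM24}. They prove that certain links of closed geodesics survive $C^0$-small changes of the metric, and that Birkhoff sections reduce every geodesic flow of a closed orientable surface to a surface map. Their first result belongs to a series showing that, in low dimension, chaos withstands rough perturbations \cite{Nit71,AMe24,ADMP23,AMS26}. In particular, a chaotic system cannot be approximated by integrable ones. We address the converse: is chaos the only obstruction?

\subsection{Integrable approximations}
Katok asked whether, in low dimension, every conservative system with zero topological entropy is a limit of integrable systems; see \cite{BH12,Bra15}. The Anosov--Katok construction shows that such a system may be ergodic, and thus far from being integrable itself.

Bramham \cite{Bra15} answered the question for the smooth irrational pseudo-rotations of the disk, that is, for area-preserving maps with a single periodic point. Using foliations by holomorphic curves, he showed that they are $C^0$ limits of conjugates of rotations. Le Calvez \cite{LC16} gave a finite-dimensional proof that works in class $C^1$. For general zero-entropy maps of the sphere, Franks and Handel \cite{FH12} and Le Calvez and Tal \cite{LT18,LT22} found a decomposition into invariant annuli that resembles the one of an integrable map. These annuli can have wild frontiers and can be nested to infinite depth, and the decomposition does not by itself provide approximations. To our knowledge, Katok's question was open beyond pseudo-rotations.

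All the maps in this article preserve the orientation.

\begin{Definition}
A $C^\infty$ diffeomorphism of $S^2$ is \emph{integrable} when it preserves a smooth area form and a non-constant Morse--Bott function.
\end{Definition}

The critical set of such a function consists of finitely many points and circles. On each regular level circle, the return map is smoothly conjugate to a rotation.

\begin{MainThm}\label{mt:sphere}
A $C^\infty$ area-preserving diffeomorphism of $S^2$ has zero topological entropy if and only if it is a $C^0$ limit of integrable diffeomorphisms.
\end{MainThm}

No assumption is made on the periodic points, which may be degenerate and non-isolated. The ``if'' part is a known consequence of \cite{Kat80,Nit71}. The ``only if'' part is a special case of the next theorem. For a compact connected surface $N$ of genus zero, we denote by $\hat N$ the sphere obtained by collapsing each boundary circle to a point.

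\begin{MainThm}\label{mt:boundary}
Let $N$ be a compact connected oriented surface of genus zero, possibly with boundary. Let $f$ be a $C^1$ diffeomorphism of $N$ with zero topological entropy that preserves a finite measure positive on non-empty open sets. Then the induced homeomorphism of $\hat N$ is a $C^0$ limit of integrable diffeomorphisms that agree with it at the collapsed points.
\end{MainThm}

\subsection{Birkhoff return maps}
Let $\gamma$ be a simple closed geodesic of a positively curved Riemannian 2-sphere. The unit vectors along $\gamma$ that point to one of its sides form a compact annulus $A$. Birkhoff \cite{Bir17} proved that $A$ is a global surface of section of the geodesic flow. The return map extends to a diffeomorphism of $A$ isotopic to the identity; see also \cite{ABHS17}.

\begin{MainThm}\label{mt:geodesic}
The geodesic flow of a positively curved Riemannian $2$-sphere has zero topological entropy if and only if its Birkhoff return map is the limit, uniformly on the compact subsets of $\interior(A)$, of integrable diffeomorphisms of $\hat A$ that fix the two collapsed points.
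\end{MainThm}

\begin{Remark}
Our results have three limitations. First, the area form preserved by an approximating map depends on that map. By Moser's theorem, each approximation is smoothly conjugate to an integrable map that preserves the original form, but we do not prove that the conjugacy can be dispensed with. The conjugacies in \cite{Bra15,LC16} are not required to preserve the area either. Second, the approximation is only in the $C^0$ topology. Third, we need genus zero, so Theorem~\ref{mt:geodesic} does not cover the Birkhoff sections of \cite{AM24}, which in general have positive genus.
\end{Remark}

\subsection{Scheme of the proof}
There are two steps. In the first, we perturb the map in the $C^0$ topology so as to create an almost dense finite invariant set whose mapping class has no pseudo-Anosov component. Closing up arbitrary recurrent orbits would not do, since they may form complicated braids. We close up only the orbits that realize the shortest return time of an open set, and we do so inside pairwise disjoint periodic annuli. These annuli come from a dichotomy: a disk without periodic points either carries a non-constant continuous first integral, or lies in a periodic annulus without periodic points.

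In the second step, we triangulate the sphere with small triangles whose vertices are the points of this set. A representative of the mapping class that creates no unnecessary crossings between the edges and their images must be close to the original map. For a class of finite order, an isometry of a hyperbolic metric with geodesic edges is such a representative. With Dehn twists the standard model fails, as one sees near the separatrix of a pendulum. We correct it by a short Hamiltonian flow, which supplies the missing saddle connections.

\subsection{Organization of the paper}
Section~\ref{s:prelim} collects the results from surface dynamics that we use. Section~\ref{s:model} carries out the second step, and is independent of the two sections after it. Section~\ref{s:annuli} constructs the periodic annuli, and Section~\ref{s:closing} closes orbits inside them. The main theorems are proved in Section~\ref{s:proofs}.

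\section{Preliminaries}\label{s:prelim}

\subsection{Mapping classes}
Let $f$ be a homeomorphism of $S^2$, and $P$ a finite invariant set with at least three points. We denote by $[f]_P$ the isotopy class of $f$ relative to $P$. We call it \emph{elementary} when its Nielsen--Thurston decomposition has no pseudo-Anosov component. In this case some power of $[f]_P$ is a product of powers of Dehn twists about disjoint curves. If $[f]_P$ is not elementary, then $\htop(f)>0$. We refer to \cite{Thu88,Boy94,FM12} for these facts.

\subsection{Fixed points}
We use two classical theorems. The first is Brouwer's lemma: if a homeomorphism of the plane has no fixed points, and an open disk is disjoint from its image, then all the iterates of the disk are pairwise disjoint. Therefore a homeomorphism of an open disk that preserves a finite measure positive on open sets has a fixed point. The second is the Cartwright--Littlewood theorem \cite{CL51}: a non-separating continuum of $S^2$ that is invariant under a homeomorphism contains a fixed point.

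The complement of an open annulus $V\subset S^2$ consists of two non-separating continua, which we call the \emph{sides} of $V$. We denote by $\hat V$ the sphere obtained by adding the two ends to $V$. A homeomorphism that preserves $V$ and has no fixed point in $V$ preserves each side, for otherwise it would induce a homeomorphism of $\hat V$ without fixed points.

\subsection{Annulus homeomorphisms}
Let $F$ be a homeomorphism of the compact annulus isotopic to the identity. Rotation numbers refer to a fixed lift of $F$ to the universal cover. A periodic orbit is \emph{monotone} when $F$ is isotopic, relative to the orbit, to a homeomorphism of finite order.

\begin{Thm}[Boyland \cite{Boy92}]\label{t:Boyland}
Let $p/q$ be a fraction in lowest terms.
\begin{itemize}
\item[(i)] If $p/q$ is in the rotation set of $F$, then $F$ has a periodic orbit of period $q$ and rotation number $p/q$.
\item[(ii)] If $q\geq2$ and such an orbit is not monotone, then the rotation set contains the Farey interval of $p/q$, whose endpoints have denominators less than $q$.\qed
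\end{itemize}
\end{Thm}

It follows that \emph{a periodic orbit whose period is the smallest among all the periodic orbits of $F$ is monotone}. Indeed, by (i) its period is the denominator of its rotation number, and then (ii) and (i) apply. A fixed point is always monotone.

\begin{Thm}[Franks \cite{Fra88}]\label{t:Franks}
If $F$ has no wandering points, then every rational number between two rotation numbers of $F$ is the rotation number of a periodic orbit.\qed
\end{Thm}

The next lemma is standard.

\begin{Lemma}\label{l:zero}
Assume that $F$ preserves a finite measure $\mu$ positive on open sets. Let $V$ be an essential invariant open annulus without fixed points. Then the rotation number is not almost everywhere equal to an integer constant on any non-empty open subset of $V$.
\end{Lemma}

\begin{proof}
Suppose that it is, and change the lift $\tilde F$ so that the constant is zero. The preimage of $V$ is a plane on which $\tilde F$ has no fixed points. Let $D$ be a lift of a small disk in the open subset. By Brouwer's lemma, its iterates are pairwise disjoint. By Egorov's theorem, $D$ has a subset $E$ of positive measure such that $\tilde F(E),\dots,\tilde F^n(E)$ lie in the union of $o(n)$ fundamental domains. This union has measure $o(n)$, whereas the iterates have total measure $n\mu(E)$.
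\end{proof}

\subsection{Homeomorphisms with zero entropy}
The following two theorems are due to Franks and Handel \cite{FH12} for smooth maps, and to Le Calvez and Tal for homeomorphisms.

\begin{Thm}[\cite{LT18}, Theorem M]\label{t:annuli}
Let $F$ be a homeomorphism of $S^2$ with zero entropy and no wandering points. The maximal invariant open annuli without fixed points are pairwise disjoint. The $\omega$-limit set of a point that lies in none of them is contained in $\Fix(F)$.\qed
\end{Thm}

We call these annuli the \emph{maximal annuli} of $F$.

\begin{Thm}[\cite{LT22}, Theorem A]\label{t:rot}
Let $F$ be a homeomorphism of the compact annulus, isotopic to the identity, with zero entropy and no wandering points. Then every point has a rotation number, which depends continuously on the point.\qed
\end{Thm}

The theorem in \cite{LT22} concerns the non-wandering, non-escaping points of the open annulus. The form above follows by attaching two collars on which the map is a product.

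\section{From elementary classes to integrable maps}\label{s:model}

This section is devoted to the following statement, which involves neither a measure nor the entropy of $f$.

\begin{Prop}\label{p:model}
Let $\TT$ be a triangulation of $S^2$ with vertex set $P$, and $f$ a homeomorphism such that $f(P)=P$ and $[f]_P$ is elementary. There exists a homeomorphism $g$, equal to $f$ on $P$ and topologically conjugate to an integrable diffeomorphism, such that for all closed triangles $\Delta,\Delta'$ of $\TT$
\begin{equation}\label{e:triangles}
g(\Delta)\cap\Delta'\neq\varnothing\quad\Longrightarrow\quad f(\Delta)\cap\Delta'\neq\varnothing.
\end{equation}
\end{Prop}

\subsection{A condition on the edges}
We identify the universal cover of $S^2\setminus P$ with the hyperbolic plane, by means of a complete metric of finite area. A lifted edge $a$ of $\TT$ has a pair of endpoints $\partial a$, which are cusps on the circle at infinity. Two pairs of points of this circle are \emph{apart} when they are disjoint and unlinked. We shall construct $g\in[f]_P$ with the following property.
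\begin{itemize}
\item[$(\star)$] If $a,b$ are lifted edges, $\tilde g$ is a lift of $g$, and the pairs $\partial a$ and $\tilde g(\partial b)$ are apart, then $a\cap\tilde g(b)=\varnothing$.
\end{itemize}

This implies \eqref{e:triangles}. Suppose that $x\in\Delta$ and $g(x)\in\Delta'$, but $f(\Delta)\cap\Delta'=\varnothing$. Then $x\notin P$, so there are lifts such that $\tilde g(\tilde\Delta)$ meets $\tilde\Delta'$. Let $\tilde f$ be the lift of $f$ that agrees with $\tilde g$ at infinity. For all edges $a$ of $\tilde\Delta'$ and $b$ of $\tilde\Delta$, the arcs $a$ and $\tilde f(b)$ are disjoint and have no common cusp, so their pairs of endpoints are apart. By $(\star)$, the ideal triangles $\tilde g(\tilde\Delta)$ and $\tilde\Delta'$ have disjoint boundaries. Neither contains the other, since they have different cusps. Hence they are disjoint, a contradiction.

Property $(\star)$ is preserved if we move $\TT$ and conjugate $g$ by the same homeomorphism isotopic to the identity relative to $P$. We may therefore replace $\TT$ with an isotopic triangulation during the construction.

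\subsection{The decomposition}
Choose $m\geq1$ such that $[f]_P^m$ is a product of powers of Dehn twists about a possibly empty family $\Gamma$ of disjoint curves. The curves are essential, non-peripheral and pairwise non-isotopic, and their exponents $k_\gamma$ are non-zero. The class $[f]_P$ permutes the curves and preserves the exponents.

Remove from $S^2$ disjoint open annuli around the curves of $\Gamma$ and open disks around the points of $P$, and call $S$ the remaining compact surface. There is a representative $\Phi\in[f]_P$ that preserves $S$ and restricts to an isometry $R$ of a hyperbolic metric on $S$ with geodesic boundary, with $R^m=\mathrm{id}$.

We call \emph{plates} the components of the preimage of $S$ in the universal cover. Behind a boundary line of a plate there is either a single cusp or, if the line borders a lifted annulus, an open interval of the circle at infinity. With a suitable sign convention for the twists, we have:
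\begin{itemize}
\item[(T)] For $w\neq0$, the lift of the multitwist $[f]_P^{mw}$ that is the identity on a plate moves every point of the interval behind a boundary line over $\gamma\in\Gamma$. It moves it counterclockwise if $wk_\gamma>0$, and clockwise if $wk_\gamma<0$.
\end{itemize}
Indeed, on the adjacent plate this lift acts as the $wk_\gamma$-th power of a generator of the stabilizer of the line. So it permutes the intervals and cusps behind that plate as this deck transformation does.

We put $\TT$ in minimal position with $\partial S$. Its edges then meet the disks in radii, cross the annuli from side to side, and meet $S$ in essential arcs, which we call \emph{segments}. An oriented segment $s$ is homotopic, with endpoints sliding on $\partial S$, to a unique oriented \emph{orthogeodesic} $\ell(s)$, that is, a geodesic arc orthogonal to $\partial S$ at both ends. The orthogeodesics of the segments are embedded, and any two of them are disjoint or coincide as sets. A bar denotes the reversal of the orientation.

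\subsection{Ordering parallel segments}
Many segments may have the same orthogeodesic. We must decide how to interleave them with the images of other segments. We record the constraints in a finite directed graph, whose vertices are the oriented segments and whose arrows have weights in $\{-1,0,1\}$.

\begin{itemize}
\item If $\ell(s)=\ell(s')$ and $s$ lies to the right of $s'$, we draw an arrow $s\to s'$ of weight $0$.
\item Suppose that $\ell(s')=R\,\ell(s)$. Lift $s$ and $s'$ to subarcs of lifted edges $b$ and $a$. Let $\tilde\Phi$ be the lift of $\Phi$ that sends the corresponding lift of $\ell(s)$ to that of $\ell(s')$. If $\tilde\Phi(\partial b)$ and $\partial a$ are apart, one of these pairs lies to the right of the other at both ends of the orthogeodesic. We draw an arrow $s\to s'$ of weight $1$ if $\tilde\Phi(\partial b)$ is on the right, and an arrow $s'\to s$ of weight $-1$ if it is on the left.
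\end{itemize}

\begin{Lemma}\label{l:heights}
There are a real function $\tau$ on the oriented segments and an $R$-invariant function $d$ on the oriented orthogeodesics with values in $\{-1,0,1\}$, both odd under reversal, such that
\begin{equation}\label{e:heights}
\tau(s)+e\,d(\ell(s))<\tau(s')\qquad\text{for every arrow $s\to s'$ of weight $e$.}
\end{equation}
If $d(\ell)\neq0$, then $\ell$ is the orthogeodesic of a segment, its two ends lie on annuli whose exponents have opposite signs, and $d(\ell)$ is the sign of the exponent at its terminal end.
\end{Lemma}

\begin{proof}
Along an arrow, the orthogeodesic stays in the same $R$-orbit. We can therefore treat one orbit at a time, with $d$ constant on it. The finite system of difference inequalities \eqref{e:heights} has a solution if and only if $wd<0$ for the total weight $w$ of every directed cycle. If there are no cycles over an orbit, we set $d=0$ on it.

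Consider a cycle based at $s$, with total weight $w$. The arrows of weight $0$ define linear orders, so the cycle contains an arrow of weight $\pm1$. Both ends of $\ell(s)$ thus lie on annuli, since otherwise the two pairs defining that arrow would share a cusp. Let $k_-$ and $k_+$ be the exponents at the initial and terminal end.

Lift the cycle to the universal cover, starting from a lifted edge $b$ that contains a lift of $s$. An arrow of weight $e$ says that a lift of $\Phi^e$ sends the endpoints of its tail edge to the right of those of its head edge, weakly if $e=0$ and strictly otherwise. Composing, we obtain a lift $\Psi$ of $\Phi^w$ that preserves the oriented lift of $\ell(s)$ and moves both endpoints of $b$ strictly to the right. On the plate, $\Psi$ is an isometry that fixes an oriented orthogeodesic, and so it is the identity. If $w=0$, then $\Psi$ is a trivial deck transformation, which is impossible. Hence $w\neq0$, and (T) applies to $\Psi^m$. A motion to the right is clockwise at the terminal end and counterclockwise at the initial end. Therefore
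\[
wk_+<0<wk_-.
\]
Setting $d=\sign(k_+)$ on the orbit, we have $wd<0$ for all its cycles. Moreover $R^w\ell(s)=\ell(s)$, and the partial weights of the cycle take all the integer values between $0$ and $w$. So every element of the orbit is the orthogeodesic of a segment.

Reversing orientations exchanges left and right. Hence $d$ is odd, and if $\tau$ solves \eqref{e:heights}, so does $s\mapsto-\tau(\bar s)$. The average of these two solutions is odd.
\end{proof}

We call $\ell$ \emph{drifting} when $d(\ell)\neq0$. The drifting orthogeodesics are pairwise disjoint embedded arcs, permuted by $R$.

\subsection{The integrable model}
Choose an $R$-invariant area form on $S$ that is the product form in Fermi coordinates near $\partial S$. Choose an $R$-invariant Morse function $H:S\to\R$ with the following properties.
\begin{itemize}
\item Near each boundary circle, $H=\sigma\cdot(1-\dist(\cdot,\partial S))$. Here $\sigma=\sign(k_\gamma)$ if the circle bounds the annulus of $\gamma$, and $\sigma=1$ if it bounds a disk.
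\item $H$ has positive derivative along every orthogeodesic with $d=1$.
\end{itemize}
By Lemma~\ref{l:heights}, these requirements are compatible. They define $H$ near the union of $\partial S$ and the drifting arcs, and it extends to an invariant Morse function \cite{Was69}. Let $\chi^t$ be the Hamiltonian flow of $H$, with the sign convention for which it crosses the arcs with $d=1$ from right to left. It commutes with $R$, and it is a rigid rotation near each boundary circle.

Fix small parameters $0<\delta\ll\eta\ll1$, and define
\[
g:=R\circ\chi^\delta\qquad\text{on }S.
\]
For $t$ in a bounded interval we define parallel copies $\ell^t$ of the orthogeodesics. If $\ell$ is drifting, we set $\ell^t:=\chi^{d(\ell)\delta t}(\ell)$. Otherwise, $\ell^t$ is the equidistant arc at signed distance $\eta t$ to the left of $\ell$. In both cases $\ell^t$ moves to the left as $t$ increases. We have
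\begin{equation}\label{e:copies}
g(\ell^t)=(R\ell)^{t+d(\ell)},
\end{equation}
exactly in the drifting case, and up to an error $O(\delta)$ otherwise. By \eqref{e:heights} for the arrows of weight $0$, the arcs $\ell(s)^{\tau(s)}$ are disjoint and are ordered as the segments are. After an isotopy of $\TT$, we may thus assume that $s=\ell(s)^{\tau(s)}$ for every segment $s$.

We extend $g$ rigidly to the disks, sending center to center. On each annulus we take coordinates $(\theta,y)\in\R/\Z\times[0,1]$ such that $\theta$ is proportional to arclength on both boundary circles. Fix a smooth non-decreasing function $\beta:[0,1]\to[0,1]$ that vanishes near $0$ and satisfies $\beta(1-y)=1-\beta(y)$. We let $g$ map each annulus to its image under $\Phi$ by
\[
(\theta,y)\mapsto\big(\theta+(1-\beta(y))r_0+\beta(y)r_1,\ y\big),
\]
composed with $(\theta,y)\mapsto(-\theta,1-y)$ if the two boundary circles are exchanged. The real numbers $r_0,r_1$ are determined modulo $\Z$ by the boundary values of $g$, and we choose them so that $g\in[f]_P$.

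We call \emph{straight} the arcs $y\mapsto((1-\beta(y))\theta_0+\beta(y)\theta_1,\,y)$. The map $g$ sends straight arcs to straight arcs. Two lifted straight arcs are disjoint if their endpoints are in the same strict order on both sides. After a last isotopy, the edges of $\TT$ cross the annuli along straight arcs.

We glue $S$, the annuli and the disks by means of their collar coordinates. Since $g$ is rigid near every boundary circle, it is a smooth diffeomorphism of the resulting smooth sphere. The area form extends to an invariant form on the disks. On an annulus whose boundary circles have lengths $L_0,L_1$, it extends as $((1-\beta)L_0+\beta L_1)\,|d\theta\wedge dy|$. The function $H$ extends radially to the disks, with one non-degenerate critical point in each. It extends to each annulus as a function of $y$, symmetric about $y=1/2$, with one non-degenerate critical circle. Hence $g$ is integrable.

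\begin{proof}[Proof of Proposition~\ref{p:model}]
It remains to verify $(\star)$. Let $\partial a$ and $\tilde g(\partial b)$ be apart. Each of the arcs $a$ and $\tilde g(b)$ meets a plate or a lifted annulus in at most one subarc, and they do not enter the same lifted disk.

Consider a plate met by both arcs. Suppose first that their subarcs correspond to different orthogeodesics of the plate. These do not cross, since otherwise $\partial a$ and $\tilde g(\partial b)$ would be linked. They have no common endpoint either, being orthogonal to the boundary. For $\eta$ and $\delta$ small, the two subarcs are therefore disjoint, and on a common boundary line their endpoints are ordered as those of the orthogeodesics. The required smallness is uniform, because only finitely many pairs of such lifts come close to each other, up to deck transformations.

Suppose now that the orthogeodesics coincide. The corresponding oriented segments are then joined by an arrow of weight $\pm1$. By \eqref{e:heights} and \eqref{e:copies}, and since $\delta\ll\eta$, the two subarcs are disjoint, and they are ordered as $\partial a$ and $\tilde g(\partial b)$ are.

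In both cases, whenever the arcs leave the plate through the same boundary line, they do so in the order prescribed by their endpoints at infinity. In a lifted annulus crossed by both arcs, they thus have the same order on the two sides. Being straight there, they are disjoint.
\end{proof}

\section{Periodic annuli}\label{s:annuli}

In this section and the next, $f$ is the homeomorphism of $S^2=\hat N$ induced by a map as in Theorem~\ref{mt:boundary}. It has zero entropy and preserves a finite measure $\mu$ positive on open sets. In particular its iterates have no wandering points, and every component of an invariant open set is periodic. Any periodic point can be \emph{blown up} to a circle on which the return map extends: we use either the circle of tangent directions or a boundary circle of $N$. This does not change the entropy.

A \emph{first integral} is a continuous $f$-invariant function $S^2\to\R$. A \emph{periodic annulus} is an open annulus $V$ whose iterates are pairwise equal or disjoint, and whose return map preserves each side. The \emph{saturation} of a set is the union of all its iterates.

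\subsection{Disks on which the first integrals are constant}
We call an open disk \emph{inert} when it contains no periodic points and every first integral is constant on it.

\begin{Lemma}\label{l:inert}
For each $n\geq1$, an inert disk $D$ is contained in a maximal annulus of $F=f^n$.
\end{Lemma}

\begin{proof}
The disk contains a recurrent point of $F$, which is not fixed. By Theorem~\ref{t:annuli}, it meets a maximal annulus $V$. Suppose that $D\not\subset V$, and take $x\in D\cap\partial V$. This point lies in no maximal annulus, so $\omega(x)\subset\Fix(F)$.

Let $K_0\ni x$ and $K_1$ be the sides of $V$. Both are $F$-invariant and contain fixed points. If $K_0$ contained a single fixed point $z$, then $(V\cup K_0)\setminus\{z\}$ would be a larger invariant annulus without fixed points. We can therefore choose fixed points $y\in\omega(x)$, $z_0\in K_0\setminus\{y\}$ and $z_1\in K_1$.

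Blow up $z_0$ and $z_1$. By Theorem~\ref{t:rot}, the rotation number is continuous on the resulting compact annulus. It is constant on each boundary circle, and so it defines a continuous $F$-invariant function $\rho$ on $S^2$. The coefficients of the polynomial $\prod_{k=0}^{n-1}(t-\rho\circ f^k)$ are first integrals, hence constant on $D$. Thus $\rho$ takes finitely many values on $D$, and is constant there. Its value is $\rho(x)=\rho(y)$, an integer. This contradicts Lemma~\ref{l:zero}, applied to the open set $D\cap V$.
\end{proof}

\begin{Lemma}\label{l:rotation}
Every inert disk $D$ lies in a periodic annulus $V(D)$ without periodic points, in which the saturation of $D$ is dense.
\end{Lemma}

\begin{proof}
Let $U\supset D$ be the component of the saturation of $D$. It is periodic and has no periodic points. The map $f$ permutes the maximal annuli of $f^n$, which are open and disjoint. By Lemma~\ref{l:inert}, the connected set $U$ lies in one of them, for every $n$.

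At most two components of $S^2\setminus U$ contain periodic points. Indeed, any three periodic points are fixed by some $f^n$, and two of them lie in the same side of the maximal annulus containing $U$. Let $V$ be the union of $U$ and of all the other components. It is a connected open set without periodic points, invariant under an iterate of $f$. It is therefore neither the sphere nor a disk, and so it is an annulus.

Suppose that $V\setminus\overline U$ has a component $Z$. It is periodic, and it lies in one of the components $K$ of $S^2\setminus U$ that we added. The connected set $S^2\setminus K$ contains $U$ and is disjoint from $Z$. Remove from $S^2$ the component of $S^2\setminus Z$ that contains $U$. What remains is a periodic open disk inside $K$. It contains a periodic point, a contradiction. Hence $U$ is dense in $V$.

Since the iterates of $U$ are equal or disjoint, so are those of $V$. The return map has no fixed point in $V$, and so it preserves the sides.
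\end{proof}

By density, every first integral is constant on the saturation of $V(D)$. For the same reason, if two inert disks have disjoint saturations, so do their annuli.

\subsection{Disks on which a first integral varies}

\begin{Lemma}\label{l:crossed}
Let $B_1,\dots,B_r$ be open disks, on each of which some first integral is non-constant. Let $Q_0$ be a finite invariant set, and $D_1,\dots,D_s$ inert disks. There exist periodic annuli $V_1,\dots,V_r$ such that $B_i$ meets both sides of $V_i$. Their saturations are disjoint from each other, from $Q_0$, and from the annuli $V(D_j)$.
\end{Lemma}

\begin{proof}
A generic linear combination $I$ of finitely many first integrals is non-constant on every $B_i$. Choose points $x_i,x_i'\in B_i$ and pairwise disjoint non-degenerate compact intervals $J_i\subset(I(x_i),I(x_i'))$ that avoid the finitely many values $I(V(D_j))$. Fix $c>0$ smaller than the measures of the annuli $V(D_j)$, and smaller than the measures of the components of $I^{-1}(\R\setminus J_i)$ containing $x_i$ or $x_i'$, for all $i$.

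Let $J\subset J_i$ be an open interval. A level set of $I$ over a point of $J$ separates $x_i$ from $x_i'$. Since the sphere is unicoherent, one of its components does. So some component $C$ of $I^{-1}(J)$ separates these points. Let $K\ni x_i$ and $K'\ni x_i'$ be the corresponding components of $S^2\setminus C$; both have measure greater than $c$. The set $V=S^2\setminus(K\cup K')$ is an open annulus with sides $K,K'$. It consists of $C$, its \emph{core}, and of the other components of $S^2\setminus C$, its \emph{holes}.

We use the following observation twice. Consider two such annuli, or iterates of them, with disjoint cores $C_1,C_2$.
\begin{itemize}
\item[(a)] If $C_2$ lies in a hole of the first annulus, then so does a side of the second. Indeed, the complement of the hole is connected and misses $C_2$, so it meets at most one side.
\item[(b)] If each core lies in a side of the other annulus, then the annuli are disjoint. Indeed, the complement of the side containing $C_2$ is connected, misses $C_2$ and contains $C_1$. So it lies in a side of the second annulus.
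\end{itemize}

First fix $i$ and take infinitely many disjoint intervals $J\subset J_i$. The holes contain neither $x_i$ nor $x_i'$, so by (a) and (b) the corresponding annuli are pairwise disjoint. They are nested, and $\mu(K)-\mu(K')$ takes different values on them. We can therefore choose one of them, $V_i$, such that
\[
\mu(V_i)<c,\qquad V_i\cap Q_0=\varnothing,\qquad\mu(K)\neq\mu(K').
\]

Now consider all the iterates of $V_1,\dots,V_r$. Their cores are equal or disjoint, being components of the invariant sets $I^{-1}(J)$. The sides have measure greater than $c$ and the holes have measure less than $c$. So equal cores give equal annuli, and by (a) and (b) disjoint cores give disjoint annuli. The return maps preserve the sides, which have different measures. Finally, $V(D_j)$ is connected, misses the cores, and is too large to fit in a hole.
\end{proof}

\section{Closing orbits}\label{s:closing}

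\subsection{Shortest returns}
Let $V$ be a periodic annulus of period $m$, and $\psi$ a homeomorphism with compact support in $V$. We say that a periodic orbit $O$ of $\psi\circ f$ that meets $V$ is \emph{monotone in $V$} when the mapping class of $(\psi\circ f)^m=\psi\circ f^m$ on $\hat V$, relative to $O\cap V$ and the two ends, has finite order.

\begin{Lemma}\label{l:close_crossed}
Let $B$ be an open disk that meets both sides of a periodic annulus $V$. There is a homeomorphism $\psi$ with compact support in $B\cap V$ such that $\psi\circ f$ has a periodic orbit that meets $B$ and is monotone in $V$.
\end{Lemma}

\begin{proof}
An arc in $B$ from one side to the other contains a properly embedded line of $V$ that joins the two ends. Let $W$ be the component of $B\cap V$ containing this line, and $F=f^m$ the return map of $V$. Let $n\geq1$ be the smallest integer with $F^n(W)\cap W\neq\varnothing$, and take $w\in W$ with $F^n(w)\in W$. Choose $\psi$ with compact support in $W$ such that $\psi(F^n(w))=w$. Then $w$ has period $n$ under $F_1=\psi\circ F$. If $n=1$, there are three marked points in $\hat V$ and the class is trivial.

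Let $n\geq2$. Move the line inside $W$ to a line $c_0$ through $w$, and set $c_k=F_1^k(c_0)$. The lines $c_0,\dots,c_{n-1}$ are pairwise disjoint, since $c_k\subset F^k(W)$ for $k<n$. Each of them contains one point of the orbit of $w$. The line $c_n$ passes through $w$ and lies in $W\cup F^n(W)$, so it misses $c_1,\dots,c_{n-1}$. Thus $c_0$ and $c_n$ lie in the same strip of $V\setminus(c_1\cup\dots\cup c_{n-1})$, whose only marked point is $w$. They are therefore isotopic relative to the orbit.

We conclude that $F_1$ permutes the isotopy classes of $2n$ arcs joining the orbit to the ends. These arcs cut $\hat V$ into disks without marked points in their interior, so the class of $F_1$ has finite order.
\end{proof}

\begin{Lemma}\label{l:close_rotation}
Let $V$ be a periodic annulus without periodic points, $D\subset V$ an open disk, and $n\geq1$ the smallest integer with $f^n(D)\cap D\neq\varnothing$. There is a homeomorphism $\psi$ with compact support in $D$ such that $\psi\circ f$ has a periodic orbit that is monotone in $V$ and meets $f^k(D)$ for all $|k|<n$.
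\end{Lemma}

\begin{proof}
Let $F=f^m$ be the return map of $V$. We compactify an end of $V$ by blowing up the corresponding side if it is a point, and by adding the circle of prime ends otherwise. Then $F$ extends to a compact annulus.

The extension has no periodic points. Suppose that it has one on the boundary, with rotation number $p/q$. If some point had a different rotation number, Theorem~\ref{t:Franks} would give periodic orbits with infinitely many rotation numbers, and some of them would lie in $V$. Hence almost every point has rotation number $p/q$. This contradicts Lemma~\ref{l:zero} for $F^q$.

Take $w\in D$ with $f^n(w)\in D$, and $\psi$ with compact support in $D$ such that $\psi(f^n(w))=w$. The set $O=\{w,f(w),\dots,f^{n-1}(w)\}$ is a periodic orbit of $\psi\circ f$. It meets $f^k(D)$ for $|k|<n$; for negative $k$, it does so at the point $f^{n+k}(w)$.

Every periodic orbit of $\psi\circ F$ in the compact annulus passes through $D$, and needs at least $n/m$ iterates to come back to $D$. So the period $n/m$ of $O\cap V$ is the smallest one. By Theorem~\ref{t:Boyland}, this orbit is monotone.
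\end{proof}

\subsection{An almost dense elementary set}
We equip $S^2$ with a round metric.

\begin{Prop}\label{p:closing}
For each $\epsilon>0$, there are a homeomorphism $f_1$ with $\dist_{C^0}(f,f_1)\leq\epsilon$ and an $\epsilon$-dense finite $f_1$-invariant set $P$ such that $[f_1]_P$ is elementary. The set $P$ contains the collapsed points of $\hat N$, and $f_1=f$ at these points.
\end{Prop}

\begin{proof}
Cover $S^2$ by finitely many open balls of diameter less than $\epsilon$. Let $Q_0$ be a finite union of periodic orbits of $f$ that contains the collapsed points and meets every ball containing a periodic point. Each remaining ball is either inert, or carries a non-constant first integral. We must produce orbits that meet all of them.

\emph{The inert balls.} We construct inert disks $D_1,\dots,D_s$ with pairwise disjoint saturations. Take an open disk $D$ in an inert ball, and examine the inert balls $B$ one at a time. If some iterate $f^k(D)$ meets $B$, shrink $D$ so that $f^k(D)\subset B$, and say that $B$ is \emph{assigned} to $D$. At the end, every inert ball is either assigned to $D$ or disjoint from its saturation. Since $D$ has no periodic points, we can shrink it further so that its shortest return time exceeds $|k|$ for each of the finitely many exponents $k$ that were used. Call the result $D_1$. Repeat the procedure with the unassigned inert balls, until none is left.

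The annuli $V(D_j)$ have pairwise disjoint saturations. Lemma~\ref{l:close_rotation} gives, for each $j$, a perturbation supported in $D_j$ and a monotone orbit that meets all the balls assigned to $D_j$.

\emph{The other balls.} Lemma~\ref{l:crossed} provides a periodic annulus for each ball without periodic points that is not inert. Lemma~\ref{l:close_crossed} then gives a perturbation supported in this ball and in this annulus, and a monotone orbit that meets the ball.

Let $\mathcal V$ be the finite family of all the iterates of the annuli used so far. Its members are pairwise disjoint and miss $Q_0$. The perturbations are supported in annuli with disjoint saturations, so they do not interfere with each other. Let $\psi$ be their product, $f_1=\psi\circ f$, and $O$ the union of the monotone orbits. Since each perturbation is supported in a ball, $\dist_{C^0}(f,f_1)\leq\epsilon$.

Every side of a member of $\mathcal V$ contains an innermost side, which meets no member of $\mathcal V$. The latter is a periodic non-separating continuum, and so it contains a periodic point. We can thus enlarge $Q_0$ to a finite $f$-invariant set $Q$ that meets every side and misses every member of $\mathcal V$. We set $P=Q\cup O$. This set meets all the balls.

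\emph{The class is elementary.} In each $V\in\mathcal V$, take a compact essential annulus $L_V$ whose interior contains $O\cap V$ and the part of the support of $\psi$ in $V$. Take a larger compact annulus $N_V\subset V$ whose interior contains $L_V\cup f^{-1}(L_{f(V)})$. Both $f(N_V)$ and $N_{f(V)}$ contain $L_{f(V)}$ in their interior. Hence there is a homeomorphism $\alpha$, isotopic to the identity by an isotopy supported in $\bigcup_V(V\setminus L_V)$, that maps $f(N_V)$ to $N_{f(V)}$ for all $V$. The maps $\alpha\circ f\in[f]_Q$ and $\alpha\circ f_1\in[f_1]_P$ both preserve $\bigcup_VN_V$, and they agree on its complement.

A pseudo-Anosov component of $[f_1]_P$ would lie either in some $N_V$ or in a component $Y$ of the complement of these annuli. The first case is excluded by monotonicity. In the second case, $Y\cap P=Y\cap Q$, and each disk of $S^2\setminus Y$ contains a point of $Q$. So the component would be an essential subsurface of $S^2\setminus Q$, and a pseudo-Anosov component of $[f]_Q$. This contradicts $\htop(f)=0$.
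\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{mt:boundary}]
We still denote by $f$ the induced homeomorphism of $\hat N$, and by $\omega_f$ its modulus of continuity. For a small $\epsilon>0$, let $f_1$ and $P$ be given by Proposition~\ref{p:closing}. Let $\TT$ be a Delaunay triangulation with vertex set $P$. The circumscribed disk of a triangle has no point of $P$ in its interior, so the triangles have diameter at most $2\epsilon$.

Let $g$ be given by Proposition~\ref{p:model}, applied to $f_1$. If $x\in\Delta$ and $g(x)\in\Delta'$, then $f_1(\Delta)$ meets $\Delta'$. Therefore
\[
\dist(g(x),f(x))\leq\diam(\Delta')+\diam(f_1(\Delta))+\epsilon\leq\omega_f(2\epsilon)+5\epsilon.
\]
We have $g=h\circ g_0\circ h^{-1}$, where $g_0$ is an integrable diffeomorphism of a smooth sphere and $h$ is a homeomorphism. A homeomorphism between closed surfaces is a uniform limit of diffeomorphisms \cite{Mun60}, which can be chosen to agree with it on a given finite set. Replacing $h$ with such a diffeomorphism, we obtain an integrable diffeomorphism that is as close to $g$ as we wish, and equal to $g$ on $P$. Letting $\epsilon\to0$ proves the theorem.
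\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt:sphere}]
One implication is Theorem~\ref{mt:boundary}. For the other, note that an integrable diffeomorphism has zero entropy. Indeed, each of its ergodic measures is carried by a level set of the Morse--Bott function, which is a finite graph, and a homeomorphism of a finite graph has zero entropy.

If $\htop(f)>0$, then $f$ has a horseshoe by Katok's theorem \cite{Kat80}. By Nitecki's theorem \cite{Nit71}, every homeomorphism that is $C^0$-close enough to $f$ near the horseshoe has an invariant compact set that factors onto it. Such a homeomorphism has positive entropy, and so it is not integrable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt:geodesic}]
The return map $f$ is a diffeomorphism of the compact annulus $A$. It preserves the finite measure induced by the Liouville form, which is positive on open sets. The return time is bounded from above and away from zero. The boundary circles of $A$ and the two orbits over $\gamma$ carry no entropy. By Abramov's formula, $f$ has zero entropy if and only if the geodesic flow does.

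If the entropy vanishes, Theorem~\ref{mt:boundary} gives the approximation. If it does not, $f$ has an ergodic measure of positive entropy on $\interior(A)$. In Katok's construction, every orbit of the horseshoe passes through a small disk, which can be chosen in $\interior(A)$. Since $\partial A$ is invariant, the horseshoe is a compact subset of $\interior(A)$. As in the proof of Theorem~\ref{mt:sphere}, no map close to $f$ near this set is integrable.
\end{proof}

\begin{thebibliography}{ABHS17}

\bibitem[ABHS17]{ABHS17} A.~Abbondandolo, B.~Bramham, U.~Hryniewicz, and P.~Salom\~ao, \emph{A systolic inequality for geodesic flows on the two-sphere}, Math. Ann. \textbf{367} (2017), 701--753.

\bibitem[ADMP23]{ADMP23} M.~R.~R.~Alves, L.~Dahinden, M.~Meiwes, and A.~Pirnapasov, \emph{$C^0$-stability of topological entropy for Reeb flows in dimension 3}, preprint, 2023.

\bibitem[AM24]{AM24} M.~R.~R.~Alves and M.~Mazzucchelli, \emph{From curve shortening to flat link stability and Birkhoff sections of geodesic flows}, arXiv:2408.11938, 2024.

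\bibitem[AMe24]{AMe24} M.~R.~R.~Alves and M.~Meiwes, \emph{Braid stability and the Hofer metric}, Ann. H. Lebesgue \textbf{7} (2024), 521--581.

\bibitem[AMS26]{AMS26} M.~R.~R.~Alves, M.~Meiwes, and B.~Sohn, \emph{Robustness of topological entropy under small area deformations}, arXiv:2608.31132, 2026.

\bibitem[Bir17]{Bir17} G.~D.~Birkhoff, \emph{Dynamical systems with two degrees of freedom}, Trans. Amer. Math. Soc. \textbf{18} (1917), 199--300.

\bibitem[Boy92]{Boy92} P.~Boyland, \emph{Rotation sets and monotone periodic orbits for annulus homeomorphisms}, Comment. Math. Helv. \textbf{67} (1992), 203--213.

\bibitem[Boy94]{Boy94} P.~Boyland, \emph{Topological methods in surface dynamics}, Topology Appl. \textbf{58} (1994), 223--298.

\bibitem[Bra15]{Bra15} B.~Bramham, \emph{Periodic approximations of irrational pseudo-rotations using pseudoholomorphic curves}, Ann. of Math. \textbf{181} (2015), 1033--1086.

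\bibitem[BH12]{BH12} B.~Bramham and H.~Hofer, \emph{First steps towards a symplectic dynamics}, Surveys in Differential Geometry XVII, Int. Press, 2012, 127--177.

\bibitem[CL51]{CL51} M.~L.~Cartwright and J.~E.~Littlewood, \emph{Some fixed point theorems}, Ann. of Math. \textbf{54} (1951), 1--37.

\bibitem[FM12]{FM12} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[Fra88]{Fra88} J.~Franks, \emph{Recurrence and fixed points of surface homeomorphisms}, Ergodic Theory Dynam. Systems \textbf{8} (1988), 99--107.

\bibitem[FH12]{FH12} J.~Franks and M.~Handel, \emph{Entropy zero area preserving diffeomorphisms of $S^2$}, Geom. Topol. \textbf{16} (2012), 2187--2284.

\bibitem[Han85]{Han85} M.~Handel, \emph{Global shadowing of pseudo-Anosov homeomorphisms}, Ergodic Theory Dynam. Systems \textbf{5} (1985), 373--377.

\bibitem[Kat80]{Kat80} A.~Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES \textbf{51} (1980), 137--173.

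\bibitem[LC16]{LC16} P.~Le Calvez, \emph{A finite dimensional approach to Bramham's approximation theorem}, Ann. Inst. Fourier \textbf{66} (2016), 2169--2202.

\bibitem[LT18]{LT18} P.~Le Calvez and F.~A.~Tal, \emph{Forcing theory for transverse trajectories of surface homeomorphisms}, Invent. Math. \textbf{212} (2018), 619--729.

\bibitem[LT22]{LT22} P.~Le Calvez and F.~A.~Tal, \emph{Topological horseshoes for surface homeomorphisms}, Duke Math. J. \textbf{171} (2022), 2519--2626.

\bibitem[Mun60]{Mun60} J.~Munkres, \emph{Obstructions to the smoothing of piecewise-differentiable homeomorphisms}, Ann. of Math. \textbf{72} (1960), 521--554.

\bibitem[Nit71]{Nit71} Z.~Nitecki, \emph{On semi-stability for diffeomorphisms}, Invent. Math. \textbf{14} (1971), 83--122.

\bibitem[Thu88]{Thu88} W.~P.~Thurston, \emph{On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. \textbf{19} (1988), 417--431.

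\bibitem[Was69]{Was69} A.~G.~Wasserman, \emph{Equivariant differential topology}, Topology \textbf{8} (1969), 127--150.

\end{thebibliography}

\end{document}
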